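\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title{Multipliers of the Hardy spaces $H^p$, $0<p\le1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{\underline{ABSTRACT}}\end{center}
We describe the space $(H^p,H^q)$ of coefficient multipliers in the open cases $0<q\le p<1$ and $p=1\le q<2$. For $q\ge p$, a function is a multiplier exactly when its backward shifts satisfy a weighted Hardy--Littlewood growth condition, with a weight common to all the shifts. In particular,
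\[
(\lambda_n)\in(H^1,H^1)\quad\Longleftrightarrow\quad
\sup_{N\ge0}\big\|(\lambda_{j+k})_{0\le j\le N\le k}\big\|_{\rm Schur}<\infty .
\]
We also characterize the Fourier multipliers of the real Hardy spaces $H^p(\R^d)$, $0<p\le1$.

As an application we prove Wiener's lemma for the whole multiplier algebra when $p<1$: the spectrum of every multiplier of $H^p$ is the closure of the range of its symbol. This fails for $p=1$. The functions operating on $(H^p,H^p)$, $p<1$, are shown to be exactly those of the Gevrey--Beurling class of order $1/p$.

\begin{flushleft}
{\bf Keywords:} Hardy space. Hadamard multiplier. Fourier multiplier. Schur multiplier. Wiener's lemma.

{\bf MSC 2020:} 30H10, 42A45, 42B15, 42B30, 47B35.
\end{flushleft}

\section{Introduction}

We write $\D$ for the unit disc, $\T$ for its boundary with normalized arc measure, and $H(\D)$ for the holomorphic functions on $\D$. The integral means of a continuous function $F$ on $\D$ are $M_p(r,F)=\|F(r\,\cdot)\|_{L^p(\T)}$, and $f\in H(\D)$ lies in the Hardy space $H^p$ if $\|f\|_p=\sup_{r<1}M_p(r,f)$ is finite.

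A sequence $\lambda=(\lambda_n)_{n\ge0}$ will be identified with $g(z)=\sum\lambda_nz^n$. It acts by the Hadamard product
\[
T_\lambda f(z)=(g*f)(z)=\sum_{n=0}^\infty\lambda_n\widehat f(n)z^n .
\]
The multiplier space $(H^p,H^q)$ consists of those $g\in H(\D)$ for which $T_\lambda$ maps $H^p$ into $H^q$. It carries the operator quasi-norm, which is finite by the closed graph theorem. We put $\M_p=(H^p,H^p)$.

Our starting point is the work of Guo and Tang \cite{GT} on the generalized Hilbert operators of \cite{GGPS}. They view the boundedness of these operators as a multiplier problem on the range of the Hilbert matrix, and show that for $p>2$ it is not decided by the expected growth condition on integral means. Norrbo, Pel\'aez and Wu \cite{NPW} strengthened the counterexample, and Ma \cite{Ma} found a square function criterion for that range. In the background, as Guo and Tang point out, is the much older problem of describing $(H^p,H^q)$ itself. This is the problem we treat, for $p\le1$.

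From now on $0<p\le1$, an integer $m>1/p-1$ is fixed, and
\[
\alpha=m+1-\frac1p,\qquad \frac1\sigma=\frac1p-\frac12,\qquad
D^{[m]}g(z)=\sum_{n=0}^\infty\binom{n+m}{m}\lambda_nz^n .
\]
Every $g\in(H^p,H^q)$ satisfies the Hardy--Littlewood condition
\begin{equation}\label{HL}
M_q(r,D^{[m]}g)=O\big((1-r)^{-\alpha}\big).
\end{equation}
This condition is sufficient for $p=1$, $q\ge2$ by Hardy and Littlewood \cite{HL} (see also \cite{SZ}), for $p<1\le q$ by Duren and Shields \cite{DS}, and also for $p<q<1$; see \cite{JVA,MP}. To our knowledge no description has been available in the remaining cases, which include $\M_1$ and all the algebras $\M_p$, $p<1$. There are sufficient conditions of H\"ormander type, such as those of Calder\'on and Torchinsky \cite{CT} and of Baernstein and Sawyer \cite{BS}. Peller \cite{Pe} observed that $\lambda\in\M_1$ if the Hankel matrix $(\lambda_{j+k})_{j,k\ge0}$ is a Schur multiplier, and Pisier \cite[Theorem 6.2]{Pi1} showed that this property characterizes the completely bounded multipliers. Arnold, Le Merdy and Zadeh \cite{ALZ} proved the analogue on the line, and note that no characterization of the bounded multipliers is known.

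Our description uses the backward shifts $B^kg(z)=\sum_n\lambda_{n+k}z^n$. Let $\C$ be the set of finitely supported sequences $c$ with $\sum|c_k|^2\le1$, and put
\begin{equation}\label{S}
G_k=D^{[m]}B^kg,\qquad S_c=\Big(\sum_{k\ge0}|c_k|^2|G_k|^2\Big)^{1/2}\quad(c\in\C).
\end{equation}
The main result (Theorems \ref{main} and \ref{weak}) is that
\[
g\in(H^p,H^q)\quad\Longleftrightarrow\quad
\sup_{c\in\C}\|S_c(r\,\cdot)\|_X=O\big((1-r)^{-\alpha}\big),
\]
where $X=L^q$ if $p\le q<2$, and $X=L^{p,\infty}$ if $q<p<1$. In the first case the supremum over $c$ can be replaced by one weight on each circle. Together with the classical results, this determines $(H^p,H^q)$ for all $q$ when $p<1$, and for all $q\ge1$ when $p=1$.

For $p=q$ the condition can be read from the coefficients (Theorem \ref{windows}). For $p=1$ it says that the corners $(\lambda_{j+k})_{j\le N\le k}$ of the Hankel matrix are uniformly bounded Schur multipliers (Theorem \ref{schur}). On $\R^d$ it says that H\"ormander's condition becomes necessary and sufficient once the Sobolev weight is replaced by an arbitrary weight with the same summability, which may depend on the scale (Theorem \ref{euclid}).

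These descriptions are precise enough to settle the spectral theory of $\M_p$. We prove that, for $0<p<1$,
\[
\lambda\in\M_p,\quad \inf_n|\lambda_n|>0\quad\Longrightarrow\quad 1/\lambda\in\M_p ,
\]
and we find all functions that operate on $\M_p$ (Theorem \ref{operate}). For measures, and for multipliers of $L^s$ with $1<s<\infty$, $s\ne2$, the corresponding implication is false and only entire functions operate \cite{HKKR,Ig,Za}. The model for our result is the theorem of Marcinkiewicz \cite{Mar} and of Rivi\`ere and Sagher \cite{RS}, by which a Gevrey class of order $1/p$ gives the functions operating on Fourier series with coefficients in $\ell^p$.

The tools are classical: atoms, Khintchine's inequality, Maurey's change of density \cite{Mau}, and Stein's method of random rotations \cite{St}. The shifts $B^kg$ also occur in Pisier's shift-bounded multipliers \cite{Pi2}. There a pointwise supremum over $k$ is taken, which gives a condition strictly stronger than boundedness.

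Section 2 contains three lemmas, and Section 3 the main result. Section 4 gives the coefficient descriptions, and Section 5 applies them to the algebra $\M_p$. Section 6 deals with $\R^d$.

We write $P\lesssim Q$ for $P\le CQ$, and $P\asymp Q$ for a two-sided estimate. Unless stated otherwise, constants depend only on $p,q,m,d$ and on fixed cut-off functions. The letters $\epsilon_k$, $\epsilon_{jk}$ denote independent random signs, and $\E$ is the expectation.

\section{Preliminaries}

We use Khintchine's inequality $\E|\sum\epsilon_kx_k|^q\asymp(\sum|x_k|^2)^{q/2}$ for all $q>0$, and the inequality
\begin{equation}\label{pconv}
\Big\|\sum_jF_j\Big\|_X^p\lesssim\sum_j\|F_j\|_X^p .
\end{equation}
The latter holds with constant one for $X=L^q$, $q\ge p$. It holds for $X=L^{p,\infty}$ when $p<1$, by \cite{STW}. The kernels $h_r(z)=(1-rz)^{-m-1}$, $0\le r<1$, satisfy
\begin{equation}\label{kernel}
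\|h_r\|_p\asymp(1-r)^{-\alpha},\qquad g*(z^kh_r)=z^kG_k(rz).
\end{equation}

Fix an integer $L>1/p$ and smooth functions $\psi,\chi\ge0$ on $\R$, supported in $[1/2,2]$ and $[1/4,4]$ respectively, such that $\sum_{j\ge0}\psi(2^{-j}t)=1$ for $t\ge1$ and $\chi=1$ on $[1/2,2]$.

\begin{lemma}\label{poly}
Let $N\ge1$ be an integer.

(a) If $\phi$ is smooth and supported in $[1/4,4]$, then $\|\sum_n\phi(n/N)z^n\|_p\lesssim\|\phi\|_{C^L}N^{1-1/p}$. Moreover, the norm of $(\phi(n/N))_n$ in $\M_p$ is bounded independently of $N$.

(b) If $P$ is a polynomial of degree at most $4N$ with values in a Euclidean space, and the points $\zeta_\nu\in\T$ have mutual angular distances at least $1/N$, then $\sum_\nu|P(\zeta_\nu)|^p\lesssim N\|P\|_p^p$.
\end{lemma}

\begin{proof}
Part (a) consists of the standard estimates for smooth Ces\`aro means; see \cite{Pa}. For (b), apply the sub-mean value property of $|P|^p$ on the disjoint discs $|z-\zeta_\nu|<1/(4N)$. They lie in the annulus $||z|-1|<1/(4N)$, in which $M_p(\rho,P)\le\max(1,\rho)^{4N}\|P\|_p\le e\|P\|_p$.
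\end{proof}

The next lemma is a holomorphic form of the atomic decomposition.

\begin{lemma}\label{atoms}
Every $f\in H^p$ is the locally uniform sum of a series
\[
f(z)=\sum_j\gamma_j\,(h_{r_j}b_j)(\eta_jz),\qquad \sum_j|\gamma_j|^p\lesssim\|f\|_p^p,
\]
where $\eta_j\in\T$, $0\le r_j<1$, $b_j\in H^2$ and $\|b_j\|_2\le(1-r_j)^{\alpha+1/2}$.
\end{lemma}

\begin{proof}
We use Coifman's theorem \cite{Co} on the circle, with a prescribed number of vanishing moments (see also \cite[Chapter III]{GR}). It writes the boundary distribution of $f$ as $\sum\gamma_ja_j$, with $\sum|\gamma_j|^p\lesssim\|f\|_p^p$. Each $a_j$ either is bounded by $1$, or is a rotation of a function $a$ supported in an arc $\{e^{i\theta}:|\theta|\le\delta\}$, $\delta\le1/4$, with
\[
|a|\le\delta^{-1/p},\qquad \int_{-\delta}^{\delta} a(e^{i\theta})\theta^l\,d\theta=0\quad(0\le l\le m).
\]
Let $P_+a(z)=\int_\T a(\zeta)(1-\bar\zeta z)^{-1}$. Then $f=\sum\gamma_jP_+a_j$ locally uniformly. For terms of the first kind take $r_j=0$ and $b_j=P_+a_j$.

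For the second kind put $r=1-\delta$ and $b=(1-rz)^{m+1}P_+a$. The $L^2$ norm of $b$ over $\{z\in\T:|1-z|\le4\delta\}$ is at most $(5\delta)^{m+1}\|a\|_2\lesssim\delta^{\alpha+1/2}$. If $|1-z|>4\delta$, we subtract from $\theta\mapsto(1-e^{-i\theta}z)^{-1}$ its Taylor polynomial of degree $m$ and find
\[
|P_+a(z)|\lesssim\frac{\delta^{m+1}\|a\|_1}{|1-z|^{m+2}},\qquad\text{so that}\qquad |b(z)|\lesssim\frac{\delta^{\alpha+1}}{|1-z|}.
\]
Hence $\|b\|_2\lesssim\delta^{\alpha+1/2}$. The constant is absorbed in $\gamma_j$.
\end{proof}

We also need a simple case of Maurey's theorem \cite{Mau}, whose proof we include.

\begin{lemma}\label{maurey}
Let $\Omega$ be $\T$, or a finite set with counting measure. Let $0<q<2$, $A>0$, and let $\{u_k\}$ be a relatively compact sequence in $C(\Omega)$ with $\|(\sum|c_k|^2|u_k|^2)^{1/2}\|_q\le A$ for all $c\in\C$. Then there is a continuous $w>0$ such that
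\[
\int_\Omega w=1,\qquad \sup_k\int_\Omega|u_k|^2w^{1-2/q}\le4A^2 .
\]
\end{lemma}

\begin{proof}
The closed convex hull of the functions $|u_k|^2+\eps$ is compact. If $\eps>0$ is small, then $\Phi(y)=\int y^{q/2}\le(2A)^q$ on this hull. Let $y$ maximize $\Phi$ there. Differentiating along the segment from $y$ to $|u_k|^2+\eps$ gives $\int|u_k|^2y^{q/2-1}\le\Phi(y)$. For $w=y^{q/2}/\Phi(y)$ this reads $\int|u_k|^2w^{1-2/q}\le\Phi(y)^{2/q}$.
\end{proof}

\section{The multiplier space $(H^p,H^q)$}

The following estimate is the reason why it suffices to test a multiplier on random combinations of the functions $z^kh_r$.

\begin{proposition}\label{key}
Let $0<q<2$, and let $X$ be $L^q(\T)$ or $L^{q,\infty}(\T)$. Let $U_0,\dots,U_K\in H(\D)$ and $S=(\sum|U_k|^2)^{1/2}$. If $0\le r<1$ and $\rho=(1+r)/2$, then
\[
\Big\|\sum_{k=0}^K\zeta^kU_k(r\zeta)\Big\|_X\le C_q(1-r)^{-1/2}\|S(\rho\,\cdot)\|_X .
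\]
\end{proposition}

\begin{proof}
Put $\delta=1-r$ and $F(\zeta)=\sum\zeta^kU_k(r\zeta)$. Divide $\T$ into arcs $I$ whose lengths lie between $\delta/8$ and $\delta/4$. Let $\zeta_I$ be the midpoint of $I$, and let $\Gamma_I$ be the circle $|u-r\zeta_I|=\delta/4$. For $\zeta\in I$ we have $|r\zeta-r\zeta_I|\le\delta/8$ and
\[
F(\zeta)=\frac1{2\pi i}\int_{\Gamma_I}\sum_k\zeta^kU_k(u)\,\frac{du}{u-r\zeta}.
\]
Thus $|F(\zeta)|^2$ is at most four times the average of $|\sum_k\zeta^kU_k(u)|^2$ over $u\in\Gamma_I$. Integrate over $\zeta\in I$, and on the right enlarge $I$ to $\T$. Parseval's identity gives
\[
\int_I|F|^2\le4\max_{\Gamma_I}S^2 .
\]

If $u\in\Gamma_I$ and $\xi\in I$, then $|u|\le\rho-\delta/4$ and $|u-\rho\xi|\le\delta$. So $u/\rho$ lies in the region $|z-\xi|\le4(1-|z|)$. Since $S^{q/2}$ is subharmonic, $S(u)^{q/2}\lesssim\mathbf M(S(\rho\,\cdot)^{q/2})(\xi)$, where $\mathbf M$ is the Hardy--Littlewood maximal operator. Put $S^*=\delta^{-1/2}\,[\mathbf M(S(\rho\,\cdot)^{q/2})]^{2/q}$. As $\mathbf M$ is bounded on $L^2$ and on $L^{2,\infty}$, we obtain
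\[
\frac1{|I|}\int_I|F|^2\lesssim\inf_I(S^*)^2,\qquad \|S^*\|_X\lesssim\delta^{-1/2}\|S(\rho\,\cdot)\|_X .
\]
H\"older's inequality on each $I$ now gives $\|F\|_q\lesssim\|S^*\|_q$. Chebyshev's inequality on each $I$ gives
\[
|\{|F|>t\}|\lesssim\int_\T\min\Big(1,\frac{(S^*)^2}{t^2}\Big)
=\frac2{t^2}\int_0^ts\,|\{S^*>s\}|\,ds\lesssim t^{-q}\|S^*\|_{q,\infty}^q .\qedhere
\]
\end{proof}

\begin{theorem}\label{main}
Let $0<p\le1$, $p\le q<2$ and $g\in H(\D)$, and define $G_k$ and $S_c$ by \eqref{S}. The following are equivalent.

(i) $g\in(H^p,H^q)$.

(ii) There is $A$ such that $M_q(r,S_c)\le A(1-r)^{-\alpha}$ for all $c\in\C$ and $0\le r<1$.

(iii) There is $A$ such that, for each $0\le r<1$, some $w_r>0$ with $\int_\T w_r=1$ satisfies
\[
\sup_{k\ge0}\int_\T|G_k(r\zeta)|^2\,w_r(\zeta)^{1-2/q}\le A^2(1-r)^{-2\alpha}.
\]
The best constants in (ii) and (iii) are comparable to $\|g\|_{(H^p,H^q)}$.
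\end{theorem}

\begin{proof}
$(i)\Rightarrow(ii)$. Let $f=h_r\sum\epsilon_kc_kz^k$. Since $p\le q<2$, Minkowski's inequality gives
\[
\big(\E\|f\|_p^q\big)^{p/q}\le\int_\T\big(\E|f|^q\big)^{p/q}\le\|h_r\|_p^p .
\]
By \eqref{kernel}, $g*f=\sum\epsilon_kc_kz^kG_k(rz)$. Therefore
\[
M_q(r,S_c)^q\lesssim\E\|g*f\|_q^q\le\|g\|_{(H^p,H^q)}^q\|h_r\|_p^q ,
\]
which is (ii).

$(ii)\Rightarrow(i)$. Put $X=L^q$. If $b$ is a polynomial and $0<s<1$, then
\[
(g*(h_rb))(s\zeta)=\sum_k\zeta^k\,s^k\widehat b(k)\,G_k(rs\zeta).
\]
Apply Proposition \ref{key} with $U_k=s^k\widehat b(k)G_k$ and with $rs$ in place of $r$. By (ii),
\begin{equation}\label{onatom}
\|(g*(h_rb))(s\,\cdot)\|_X\lesssim A(1-rs)^{-\alpha-1/2}\|b\|_2\le A(1-r)^{-\alpha-1/2}\|b\|_2 .
\end{equation}
Hadamard multiplication by $g$ is continuous for locally uniform convergence, so \eqref{onatom} extends to all $b\in H^2$. It also commutes with rotations. Hence Lemma \ref{atoms} and \eqref{pconv} yield
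\begin{equation}\label{suff}
\sup_{s<1}\|(g*f)(s\,\cdot)\|_X\lesssim A\|f\|_p,\qquad f\in H^p .
\end{equation}

$(ii)\Leftrightarrow(iii)$. Taking $r=0$ in (ii) shows that $|\lambda_k|\le A$. So $\{G_k\}$ is a normal family, and Lemma \ref{maurey} applies to $u_k=G_k(r\,\cdot)$. Conversely, H\"older's inequality gives $M_q(r,S_c)^2\le\int_\T S_c(r\,\cdot)^2w_r^{1-2/q}$.
\end{proof}

\begin{theorem}\label{weak}
Let $0<q<p<1$ and $g\in H(\D)$. Then
\[
\|g\|_{(H^p,H^q)}\asymp\sup_{0\le r<1}\ \sup_{c\in\C}\ (1-r)^\alpha\|S_c(r\,\cdot)\|_{L^{p,\infty}} .
\]
In particular, $g\in(H^p,H^q)$ if and only if the right side is finite.
\end{theorem}

\begin{proof}
If the right side equals $A<\infty$, the proof of \eqref{suff} applies with $X=L^{p,\infty}$. This space embeds in $L^q$, so $\|g\|_{(H^p,H^q)}\lesssim A$.

Conversely, let $g\in(H^p,H^q)$. Suppose that $E=\{\zeta:S_c(r\zeta)>t\}$ has positive measure, and put $J=\lceil1/|E|\rceil$. The union of $J$ independent random rotations of $E$ has expected measure $1-(1-|E|)^J>1/2$. So we can fix $\eta_1,\dots,\eta_J\in\T$ with $|\bigcup\bar\eta_jE|>1/2$. Let
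\[
f(z)=\sum_{j=1}^J\sum_k\epsilon_{jk}c_k(\eta_jz)^kh_r(\eta_jz).
\]
Then
\begin{align*}
\E\|f\|_p^p&\le\int_\T\Big(\sum_j|h_r(\eta_j\zeta)|^2\Big)^{p/2}\le J\|h_r\|_p^p,\\
\E\|g*f\|_q^q&\gtrsim\int_\T\Big(\sum_jS_c(r\eta_j\zeta)^2\Big)^{q/2}\ge\frac{t^q}2 .
\end{align*}
Since $\E\|f\|_p^q\le(\E\|f\|_p^p)^{q/p}$ and $J\le2/|E|$, we get $t|E|^{1/p}\lesssim\|g\|_{(H^p,H^q)}(1-r)^{-\alpha}$.
\end{proof}

\begin{remark}
By duality, Theorem \ref{main} with $p=1$ also describes $(BMOA,BMOA)$ and $(H^s,BMOA)$ for $2<s<\infty$.
\end{remark}

\section{Two coefficient descriptions of the multiplier space $\M_p$}

Let $\mathcal F$ be a family of functions on a set $E\subset\R^d$. We define $[\mathcal F]_p$ as the infimum of the numbers $A$ with the following property. There are countably many frequencies $\theta_\nu\in\R^d$, not necessarily distinct, and numbers $a_\nu>0$ with $\sum a_\nu^\sigma\le1$, such that every $u\in\mathcal F$ can be written as
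\begin{equation}\label{rep}
u(\xi)=\sum_\nu a_\nu x_\nu e^{i\theta_\nu\cdot\xi}\quad(\xi\in E),\qquad \sum_\nu|x_\nu|^2\le A^2 .
\end{equation}
Only the numbers $x_\nu$ may depend on $u$. By H\"older's inequality,
\begin{equation}\label{holder}
\sum_\nu|a_\nu x_\nu|^p\le A^p .
\end{equation}
So the series converges absolutely and $|u|\le A$.

For a sequence $\lambda$ and an integer $N\ge1$, let $\W_N(\lambda)$ be the family of functions
\[
n\longmapsto\lambda_{k+n},\qquad n\in\Z\cap[N/2,2N],
\]
where $k=0,1,2,\dots$. The multipliers of $L^p(\T)$, $p<1$, are the exponential sums with coefficients in $\ell^p$, by a theorem of Oberlin \cite{Ob}. The next result shows that the multipliers of $H^p$ are locally of this form, and identifies the uniformity required.

\begin{theorem}\label{windows}
For $0<p\le1$ and every sequence $\lambda$,
\[
\|\lambda\|_{\M_p}\asymp|\lambda_0|+\sup_{N\ge1}[\W_N(\lambda)]_p .
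\]
The supremum may be restricted to $N=1,2,4,\dots$, and the frequencies may be taken to be $\theta_\nu=2\pi\nu/(4N)$, $0\le\nu<4N$.
\end{theorem}

\begin{proof}
Let $\lambda\in\M_p$ have norm one. Put $V=\sum\chi(n/N)z^n$ and $P_k=B^kg*V$. Testing on $V\sum\epsilon_kc_kz^k$ as in Theorem \ref{main}, and using Lemma \ref{poly}(a), we get
\[
\Big\|\Big(\sum_k|c_k|^2|P_k|^2\Big)^{1/2}\Big\|_p\lesssim N^{1-1/p},\qquad c\in\C .
\]
Let $\theta_\nu=2\pi\nu/(4N)$ and $u_k(\nu)=P_k(e^{-i\theta_\nu})/(4N)$. Since $\deg P_k<4N$, discrete Fourier inversion gives $\lambda_{k+n}=\sum_\nu u_k(\nu)e^{in\theta_\nu}$ for $N/2\le n\le2N$. By Lemma \ref{poly}(b),
\[
\sum_\nu\Big(\sum_k|c_k|^2|u_k(\nu)|^2\Big)^{p/2}\lesssim N^{-p}\cdot N\cdot N^{p-1}=1 .
\]
Take $w$ from Lemma \ref{maurey} with $q=p$, and put $a_\nu=w(\nu)^{1/\sigma}$. Then $\sum a_\nu^\sigma=1$ and $\sum_\nu|u_k(\nu)/a_\nu|^2\lesssim1$ for all $k$. Hence $[\W_N(\lambda)]_p\lesssim1$. Clearly $|\lambda_0|\le1$.

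Conversely, suppose that $|\lambda_0|<A$ and $[\W_N(\lambda)]_p<A$ for $N=1,2,4,\dots$. Then $|\lambda_k|\le A$ for all $k$. Denote the data in \eqref{rep} by $\theta^N_\nu$, $a^N_\nu$, $x^N_{k,\nu}$. For $0<r<1$ put
\[
\Psi_N(z)=\sum_n\psi(n/N)\binom{n+m}mr^nz^n .
\]
The $C^L$ norm of $t\mapsto\psi(t)\binom{Nt+m}mr^{Nt}$ is $\lesssim N^m(1+N\log\frac1r)^Lr^{N/2}\lesssim N^mr^{N/4}$. So Lemma \ref{poly}(a) gives, summing over dyadic $N$,
\begin{equation}\label{PsiN}
\sum_N\|\Psi_N\|_p^p\lesssim\sum_NN^{\alpha p}r^{Np/4}\lesssim(1-r)^{-\alpha p}.
\end{equation}
The partition of unity yields
\[
G_k(r\zeta)=\lambda_k+\sum_N\sum_\nu a^N_\nu x^N_{k,\nu}\Psi_N(e^{i\theta^N_\nu}\zeta).
\]
For $c\in\C$ let $y^N_\nu=(\sum_k|c_k|^2|x^N_{k,\nu}|^2)^{1/2}$, so that $\sum_\nu(y_\nu^N)^2\le A^2$. By the triangle inequality in $\ell^2$,
\[
S_c(r\zeta)\le A+\sum_N\sum_\nu a^N_\nu y^N_\nu|\Psi_N(e^{i\theta^N_\nu}\zeta)| .
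\]
Now \eqref{holder} and \eqref{PsiN} give $M_p(r,S_c)\lesssim A(1-r)^{-\alpha}$, and Theorem \ref{main} applies.
\end{proof}

Recall that the norm of a matrix $(\mu_{jk})$ as a Schur multiplier of the bounded operators on $\ell^2$ is
\[
\|(\mu_{jk})\|_{\rm Schur}=\inf\Big\{\sup_k\|x_k\|\,\sup_j\|y_j\|:\ \mu_{jk}=\langle x_k,y_j\rangle\Big\},
\]
where the vectors lie in a Hilbert space; see \cite[Theorem 5.1]{Pi1}.

\begin{theorem}\label{schur}
For every sequence $\lambda$,
\[
\|\lambda\|_{(H^1,H^1)}\asymp\sup_{N\ge0}\big\|(\lambda_{j+k})_{0\le j\le N\le k}\big\|_{\rm Schur}.
\]
\end{theorem}

\begin{proof}
Here $\sigma=2$. For $N=0$ the Schur norm is $\sup|\lambda_k|\le\|\lambda\|_{\M_1}$. For $N\ge1$ and $0\le j\le N\le k$, a representation of $\W_N(\lambda)$ gives
\[
\lambda_{j+k}=\lambda_{(k-N)+(N+j)}=\sum_\nu x_{k-N,\nu}\cdot a_\nu e^{i(N+j)\theta_\nu}.
\]
So the Schur norm is at most $[\W_N(\lambda)]_1\lesssim\|\lambda\|_{\M_1}$.

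Conversely, let the supremum be less than $A$. Then $|\lambda_k|\le A$, and discrete Fourier inversion gives $[\W_N(\lambda)]_1\lesssim A$ for $N=1,2$. By Theorem \ref{windows} it remains to treat $N=4R$ with $R$ a positive integer. Write $\lambda_{j+k}=\langle x_k,y_j\rangle$ for $j\le R\le k$, with $\|x_k\|\le A$ and $\|y_j\|\le1$. In the direct sum of eight copies of the Hilbert space put $\tilde x_k=(x_k,x_{k+R},\dots,x_{k+7R})$. For $j=sR+j'$ with $0\le s\le7$ and $0\le j'<R$, let $\tilde y_j$ have $y_{j'}$ in position $s$ and zeros elsewhere. Then
\[
\lambda_{j+k}=\langle\tilde x_k,\tilde y_j\rangle,\qquad 0\le j<8R,\quad k\ge R .
\]
For $\theta_\nu=2\pi\nu/(16R)$, $0\le\nu<16R$, and $k\ge0$, define
\[
X_k(\nu)=\sum_{R\le l<2R}e^{-il\theta_\nu}\tilde x_{k+l},\qquad
Y(\nu)=\sum_{0\le j<8R}e^{ij\theta_\nu}\tilde y_j .
\]
Each $n\in[2R,8R]$ equals $l+j$ for exactly $R$ of these pairs, and always $l+j<16R$. Hence
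\[
\lambda_{k+n}=\frac1{16R^2}\sum_\nu\langle X_k(\nu),Y(\nu)\rangle e^{in\theta_\nu},\qquad N/2\le n\le2N .
\]
By Parseval's identity, $\sum_\nu\|X_k(\nu)\|^2\le128R^2A^2$ and $\sum_\nu\|Y(\nu)\|^2\le128R^2$. Discard the indices with $Y(\nu)=0$ and take $a_\nu=\|Y(\nu)\|/(12R)$. This gives $[\W_N(\lambda)]_1\le9A$.
\end{proof}

\begin{remark}\label{example}
The shifts cannot be omitted from Theorem \ref{main}. Let $\{\zeta_j\}$ be dense in $\T$ and $\lambda_n=\sum_{j\ge1}\chi(16^{-j}n)\zeta_j^n$. The proof of \eqref{PsiN} shows that \eqref{HL} holds with $q=p$. On the other hand, for each $\eta\in\T$ a subsequence of $|G_{16^j}(r\zeta)|$ tends to $|h_r(\eta\zeta)|$ uniformly on $\T$. Take $r=1-1/N$, let $\eta$ run through the $N$th roots of unity, and put $c_k=N^{-1/2}$ at $N$ corresponding indices. This gives $\sup_cM_p(r,S_c)\gtrsim N^{m+1/2}$. Since $m+1/2>\alpha$, we have $\lambda\notin\M_p$.
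\end{remark}

\section{Algebraic structure of the multiplier space $\M_p$}

Under termwise operations $\M_p$ is a complete algebra, $\|\cdot\|_{\M_p}^p$ is subadditive, and $\sup|\lambda_n|\le\|\lambda\|_{\M_p}$. Complex conjugation preserves the norm, because $f\mapsto\overline{f(\bar z)}$ is an isometry of $H^p$. The power series of the exponential gives only $\|e^{i\lambda}\|\le\exp(C\|\lambda\|)$ for large $\|\lambda\|$. For real $\lambda$ and $p<1$, Theorem \ref{windows} leads to a subexponential bound.

\begin{proposition}\label{exp}
If $\mathcal F$ is a family of real functions, then $[\{e^{iu}:u\in\mathcal F\}]_p\le\exp(C[\mathcal F]_p^p)$. Consequently, every real $\lambda\in\M_p$ satisfies
\[
\|e^{i\lambda}\|_{\M_p}\le C\exp\big(C\|\lambda\|_{\M_p}^p\big).
\]
\end{proposition}

\begin{proof}
Let $A>[\mathcal F]_p$. After rescaling $a_\nu$ and $x_\nu$ in \eqref{rep}, we may assume that $\sum a_\nu^\sigma\le A^p$ and $\sum|x_\nu|^2\le A^p$. Put $v_\nu=a_\nu x_\nu$. Then $\sum|v_\nu|^p\le A^p$ and, as $u$ is real, $u(\xi)=\sum\operatorname{Re}(v_\nu e^{i\theta_\nu\cdot\xi})$.

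For $v\in\mathbb C$ expand $\exp(i\operatorname{Re}(ve^{is}))=\sum_{l\in\Z}\kappa_l(v)e^{ils}$. We have $|\kappa_0(v)|\le1$ and $|\kappa_0(v)-1|\le|v|$. Parseval's identity for the $L$th derivative in $s$ gives
\begin{equation}\label{bessel}
\sum_{l\ne0}l^{2L}|\kappa_l(v)|^2\le C|v|^2(1+|v|)^{2L}.
\end{equation}
Since $\sum|v_\nu|<\infty$, the product of these expansions can be multiplied out with absolute convergence:
\[
e^{iu(\xi)}=\sum_\beta\Big(\prod_\nu\kappa_{\beta_\nu}(v_\nu)\Big)e^{i\theta'_\beta\cdot\xi},\qquad \theta'_\beta=\sum_\nu\beta_\nu\theta_\nu .
\]
Here $\beta$ runs through the countable set of finitely supported integer sequences. Define
\[
a'_\beta=\prod_{\nu:\,\beta_\nu\ne0}a_\nu|\beta_\nu|^{-L},\qquad
x'_\beta=\frac1{a'_\beta}\prod_\nu\kappa_{\beta_\nu}(v_\nu).
\]
Neither $\theta'_\beta$ nor $a'_\beta$ depends on $u$. Since $L\sigma>1$,
\[
\sum_\beta(a'_\beta)^\sigma\le\prod_\nu(1+Ca_\nu^\sigma)\le e^{CA^p}.
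\]
By \eqref{bessel} and the inequality $\log(1+t)\le t^p/p$,
\[
\sum_\beta|x'_\beta|^2\le\prod_\nu\big(1+C|x_\nu|^2\big)(1+|v_\nu|)^{2L}
\le\exp\Big(C\sum_\nu|x_\nu|^2+\frac{2L}p\sum_\nu|v_\nu|^p\Big)\le e^{CA^p}.
\]
Normalizing $a'$ proves the first assertion. The second follows from Theorem \ref{windows}.
\end{proof}

The next lemma builds one multiplier out of infinitely many pieces.

\begin{lemma}\label{glue}
Let $\Phi_1,\Phi_2,\dots$ be smooth functions supported in $[1/4,4]$, and suppose that the sequences $(\Phi_j(n/N))_n$ are bounded in $\M_p$ uniformly in $j$ and $N$. If each integer $N_j$ is large enough in terms of the preceding ones, then $\lambda_n=\sum_j\Phi_j(n/N_j)$ defines an element of $\M_p$.
\end{lemma}

\begin{proof}
We may assume that the uniform bound is $1$. For a sequence $\mu$, form $G_k$ and $S_c$ from $\mu$, and let $\mathcal N_r(\mu)=(1-r)^\alpha\sup_cM_p(r,S_c)$. Then $\mathcal N_r^p$ is subadditive, and $\sup_r\mathcal N_r(\mu)\asymp\|\mu\|_{\M_p}$ by Theorem \ref{main}. We need two observations.

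(a) If $\mu$ is finitely supported, the functions $S_c$ are uniformly bounded. So $\mathcal N_r(\mu)\to0$ as $r\to1$.

(b) If $|\mu_n|\le1$ and $|\mu_{n+1}-\mu_n|\le(1-r)^{1+1/p}$ for all $n$, then $\mathcal N_r(\mu)\lesssim1$. Indeed,
\[
|G_k(r\zeta)-\mu_kh_r(\zeta)|\le(1-r)^{1+1/p}\sum_nn\binom{n+m}mr^n\le(m+1)(1-r)^{-\alpha}.
\]

Write $\mu^j=(\Phi_j(n/N_j))_n$. We choose radii $0=r_1<r_2<\cdots$ tending to $1$ along with the $N_j$. Once $N_1,\dots,N_{j-1}$ are fixed, (a) provides $r_j$ such that $\mathcal N_r(\sum_{l<j}\mu^l)\le1$ for $r\ge r_j$. Then take any $N_j\ge16N_{j-1}$ with $\|\Phi_j'\|_\infty/N_j\le2^{-j}(1-r_j)^{1+1/p}$. The $\mu^j$ have disjoint supports. For $r_j\le r<r_{j+1}$ split
\[
\lambda=\sum_{l<j}\mu^l+\mu^j+\sum_{l>j}\mu^l .
\]
The quantity $\mathcal N_r$ is $\lesssim1$ for the first term by construction, for the second by hypothesis, and for the third by (b).
\end{proof}

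We say that $F:\R\to\mathbb C$ \emph{operates} on $\M_p$ if $F(\lambda)=(F(\lambda_n))_n\in\M_p$ for every real $\lambda\in\M_p$. The Gevrey--Beurling class $\mathcal G_{1/p}$ consists of the $F\in C^\infty(\R)$ such that
\[
\sup_{n\ge0}\ \max_{|x|\le R}\frac{|F^{(n)}(x)|}{\eps^n(n!)^{1/p}}<\infty\qquad\text{for all }R,\eps>0 .
\]
It is an algebra. For $p<1$ it contains the Gevrey classes of order $s\in(1,1/p)$, and hence cut-off functions.

\begin{theorem}\label{operate}
Let $0<p<1$. A function $F:\R\to\mathbb C$ operates on $\M_p$ if and only if $F\in\mathcal G_{1/p}$. In that case $\lambda\mapsto F(\lambda)$ maps bounded sets of real multipliers to bounded sets.
\end{theorem}

\begin{proof}
\emph{Sufficiency.} Let $\lambda$ be real with $\|\lambda\|_{\M_p}\le R$. Multiplying $F$ by a cut-off equal to $1$ on $[-R,R]$ and periodizing, we may assume that $F(x)=\sum_lF_le^{ilx/T}$. For every $\eps>0$, integration by parts gives
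\[
|F_l|^p\,\frac1{n!}\Big(\frac{|l|}{\eps T}\Big)^{pn}\le C_\eps,\qquad n\ge0 .
\]
Multiply by $2^{-n}$ and sum over $n$. We find $|F_l|^p\le2C_\eps\exp(-\frac12(|l|/\eps T)^p)$. If $\eps$ is small in terms of $R$, Proposition \ref{exp} shows that $\sum_l|F_l|^p\|e^{il\lambda/T}\|_{\M_p}^p$ converges, with a bound depending only on $p$, $F$ and $R$.

\emph{Necessity.} Suppose that $F$ operates. Put $W_N=\sum\psi(n/N)z^n$, so that $\|W_N\|_p^p\lesssim N^{p-1}$.

\emph{Step 1: $F$ is continuous.} Let $x_j\to x$. It suffices to show that $F(x_j)\to F(x)$ along a subsequence, so we may assume that $\sum|x_j-x|^p2^{j(1-p)}<\infty$. Let $\lambda_n=x_j$ for $n=2^j$, and $\lambda_n=x$ otherwise. The Hardy--Littlewood estimate $|\widehat f(n)|\lesssim n^{1/p-1}\|f\|_p$ shows that $\lambda\in\M_p$. The multiplier $F(\lambda)-F(x)$ sends $W_{2^j}$ to $(F(x_j)-F(x))z^{2^j}$. Since $\|W_{2^j}\|_p\to0$, the claim follows.

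\emph{Step 2: a uniform bound.} Fix $R>0$. For $K\ge1$ and $x\in\R$ put $\eps_K=RK^{-1/p}$ and
\[
H_{x,K}(\theta)=F\Big(x+\eps_K\sum_{\nu=1}^K\cos\theta_\nu\Big),\qquad\theta\in(\R/2\pi\Z)^K .
\]
We claim that
\begin{equation}\label{unif}
C_R:=\sup_{K\ge1}\ \sup_{|x|\le R}\ \sum_{\beta\in\Z^K}|\widehat H_{x,K}(\beta)|^p<\infty .
\end{equation}
Suppose not. Given $j$, choose $x$, $K$ and a finite set $\mathcal B\subset\Z^K$ over which the sum exceeds $j$. Let $\tau=T\tau^0$, where $\tau^0\in\R^K$ has rationally independent coordinates. As $T\to\infty$,
\[
I_\beta:=\int\psi(t)H_{x,K}(t\tau)e^{-it\beta\cdot\tau}\,dt\longrightarrow\widehat H_{x,K}(\beta)\int\psi .
\]
This follows from the Riemann--Lebesgue lemma, after uniform approximation of $H_{x,K}$ by trigonometric polynomials. Fix $T$ so large that $\sum_{\mathcal B}|I_\beta|^p>j(\int\psi)^p$ and the numbers $\beta\cdot\tau$, $\beta\in\mathcal B$, are at least $1$ apart. Put
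\[
\phi_j(t)=x+\eps_K\sum_{\nu=1}^K\cos(\tau_\nu t),\qquad P_{j,N}(z)=\sum_n\psi(n/N)F(\phi_j(n/N))z^n .
\]
The numbers $N^{-1}P_{j,N}(e^{-i\beta\cdot\tau/N})$ are Riemann sums for $I_\beta$. So Lemma \ref{poly}(b) gives
\begin{equation}\label{large}
\|P_{j,N}\|_p^p\gtrsim jN^{p-1}\gtrsim j\|W_N\|_p^p\qquad\text{for all sufficiently large }N .
\end{equation}

Rotations are isometries of $H^p$, so $\|(\phi_j(n/N))_n\|_{\M_p}^p\le R^p+2K\eps_K^p=3R^p$. By Lemma \ref{poly}(a), we can apply Lemma \ref{glue} to $\Phi_j=\chi\phi_j$, choosing $N_j$ so large that \eqref{large} also holds. The resulting real $\lambda\in\M_p$ satisfies $T_{F(\lambda)}W_{N_j}=P_{j,N_j}$. This contradicts $F(\lambda)\in\M_p$ and proves \eqref{unif}.

\emph{Step 3: the derivatives.} Let $1\le n\le K$. If $F$ is smooth, integration by parts gives
\[
\frac1{2\pi}\int_0^{2\pi}F(y+\eps\cos\theta)e^{-i\theta}d\theta
=\frac\eps2\int_0^{2\pi}F'(y+\eps\cos\theta)\frac{\sin^2\theta}\pi\,d\theta .
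\]
Hence, for each of the $\binom Kn$ vectors $\beta\in\{0,1\}^K$ with exactly $n$ ones,
\[
\widehat H_{x,K}(\beta)=(\eps_K/2)^n\,\frac{d^n}{dx^n}\E F(x+Z_K).
\]
Here $Z_K$ is a sum of $K$ independent symmetric random variables bounded by $\eps_K$, and its law does not depend on $F$ or $\beta$. By approximation, the identity holds for continuous $F$ in the sense of distributions in $x$. So \eqref{unif} gives
\[
\Big|\frac{d^n}{dx^n}\E F(x+Z_K)\Big|\le C_R^{1/p}\Big(\frac2R\Big)^n\Big(K^n\Big/\binom Kn\Big)^{1/p}\qquad\text{on }(-R,R).
\]
We have $|Z_K|\le R$ and $\E Z_K^2\le K\eps_K^2\to0$. Thus $\E F(x+Z_K)\to F(x)$ locally uniformly as $K\to\infty$, and the distributional derivatives of $F$ satisfy
\begin{equation}\label{gevrey}
|F^{(n)}|\le C_R^{1/p}(2/R)^n(n!)^{1/p}\qquad\text{on }(-R,R).
\end{equation}
As $n$ and $R$ are arbitrary, $F$ is smooth and belongs to $\mathcal G_{1/p}$.
\end{proof}

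\begin{corollary}\label{wiener}
Let $0<p<1$. If $\|\lambda\|_{\M_p}\le1$ and $\inf|\lambda_n|\ge\delta>0$, then $\|1/\lambda\|_{\M_p}\le C(p,\delta)$. Consequently, for every $\lambda\in\M_p$ the spectrum of $T_\lambda$ on $H^p$ is $\overline{\{\lambda_n:n\ge0\}}$. Both assertions are false for $p=1$.
\end{corollary}

\begin{proof}
Choose $F\in\mathcal G_{1/p}$ with $F(x)=1/x$ on $[\delta^2,1]$. Then $1/\lambda=\bar\lambda F(|\lambda|^2)$, and Theorem \ref{operate} applies. The formula for the spectrum follows, since each $\lambda_n$ is an eigenvalue.

Steps 2 and 3 above remain valid for $p=1$ if $F$ is continuous. For $F(x)=1/(x-i)$ we have $|F^{(n)}(0)|=n!$, which violates \eqref{gevrey} when $R>2$. So there is a real $\lambda\in\M_1$ with $1/(\lambda-i)\notin\M_1$.
\end{proof}

\section{The multiplier space of $H^p(\R^d)$}

Let $H^p(\R^d)$ be the real Hardy space, and let $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. A bounded function $\lambda$ belongs to $\M_p(\R^d)$ if the operator given by $\widehat{T_\lambda f}=\lambda\widehat f$ is bounded in the $H^p$ quasi-norm on $H^p\cap L^2$. Such functions are continuous away from the origin, so we assume this of $\lambda$ throughout.

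Let $Q=[-1,1]^d$ and $Z=\{k\in\Z^d:|k|_\infty\ge3\}$, and fix $\phi\in C_c^\infty((-2,2)^d)$ with $\phi=1$ on $Q$. For $t>0$ let $\W_t(\lambda)$ be the family of functions $\xi\mapsto\lambda(t(k+\xi))$ on $Q$, where $k\in Z$. Put
\[
u_{t,k}(x)=(2\pi)^{-d}\int\phi(\xi)\lambda(t(k+\xi))e^{-ix\cdot\xi}\,d\xi .
\]
We write $\|\cdot\|_W$ for the $L^2$ Sobolev norm of a fixed integer order greater than $d/\sigma$. Three known facts will be used.

(A) If $\widehat f$ vanishes on $Q$, then $\|f\|_{H^p}\lesssim\|\widehat f\|_W$. This is a case of the molecular theorem of Taibleson and Weiss \cite{TW}.

(B) If $\widehat v$ is supported in $2Q$, then $\sum_{\nu\in\Z^d}|v(\nu)|^p\lesssim\|v\|_{L^p}^p$. This is the Plancherel--P\'olya inequality; see \cite[Section 1.3]{Tr}.

(C) A linear operator that is bounded on $L^2$, and maps all $(p,2)$-atoms into a bounded subset of $H^p$, is bounded on $H^p$; see \cite{ZH}.

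\begin{theorem}\label{euclid}
Let $0<p\le1$, and let $\lambda$ be bounded and continuous on $\R^d\setminus\{0\}$. The following are equivalent, with comparable constants.

(i) $\lambda\in\M_p(\R^d)$.

(ii) There is $A$ such that, for each $t>0$, some positive sequence $(a_\nu)_{\nu\in\Z^d}$ satisfies
\[
\sum_\nu a_\nu^\sigma\le1,\qquad \sup_{k\in Z}\sum_\nu\frac{|u_{t,k}(\nu)|^2}{a_\nu^2}\le A^2 .
\]

(iii) $\sup_{t>0}[\W_t(\lambda)]_p<\infty$.
\end{theorem}

\begin{proof}
$(i)\Rightarrow(ii)$. By dilation and homogeneity we may assume that $t=1$ and that $\lambda$ has norm one. Write $u_k=u_{1,k}$. For $c\in\C$, now indexed by $Z$, let $\widehat f=\sum\epsilon_kc_k\phi(\cdot-k)$. By (A), $\|f\|_{H^p}\lesssim1$. Moreover $T_\lambda f(x)=\sum\epsilon_kc_ke^{ik\cdot x}u_k(-x)$ and $\|T_\lambda f\|_{L^p}\lesssim\|T_\lambda f\|_{H^p}$. Apply (B) to $\sum\epsilon_kc_ku_k$ and use Khintchine's inequality. We get
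\[
\sum_{\nu\in\Z^d}\Big(\sum_k|c_k|^2|u_k(\nu)|^2\Big)^{p/2}\lesssim\int_{\R^d}\Big(\sum_k|c_k|^2|u_k|^2\Big)^{p/2}\lesssim\E\|T_\lambda f\|_{L^p}^p\lesssim1 .
\]
Lemma \ref{maurey} gives a weight on each finite set $\{|\nu|\le J\}$. Extend it by zero, average it with a fixed positive probability on $\Z^d$, and pass to a pointwise convergent subsequence as $J\to\infty$. By Fatou's lemma, the limit $w>0$ satisfies $\sum w\le1$ and $\sum|u_k|^2w^{1-2/p}\lesssim1$. Take $a=w^{1/\sigma}$.

$(ii)\Rightarrow(iii)$. The numbers $u_{t,k}(\nu)$ are the Fourier coefficients on $[-\pi,\pi]^d$ of the continuous function $\phi\,\lambda(t(k+\cdot))$. They are summable by \eqref{holder}, so the Fourier series gives \eqref{rep} on $Q$.

$(iii)\Rightarrow(i)$. Let the supremum be less than $A$. We first show that
\begin{equation}\label{high}
\|T_{\lambda(t\,\cdot)}f\|_{H^p}\lesssim A\|\widehat f\|_W\qquad\text{if }t>0\text{ and }\widehat f=0\text{ on }3Q .
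\end{equation}
Choose a smooth $\omega$ supported in $Q$ with $\sum_{k\in\Z^d}\omega(\cdot-k)=1$. Then $\omega(\cdot-k)\widehat f=0$ unless $k\in Z$. Inserting a representation of $\W_t(\lambda)$ gives
\[
T_{\lambda(t\,\cdot)}f=\sum_\nu a_\nu F_\nu(\cdot+\theta_\nu),\qquad
\widehat F_\nu=\sum_{k\in Z}x_{k,\nu}e^{-i\theta_\nu\cdot k}\,\omega(\cdot-k)\widehat f .
\]
The cubes $k+Q$ have bounded overlap, so
\[
\sum_\nu\|\widehat F_\nu\|_W^2\lesssim\sum_k\sum_\nu|x_{k,\nu}|^2\|\omega(\cdot-k)\widehat f\|_W^2\lesssim A^2\|\widehat f\|_W^2 .
\]
By (A) and H\"older's inequality, $\sum a_\nu^p\|F_\nu\|_{H^p}^p\lesssim A^p\|\widehat f\|_W^p$. This proves \eqref{high}.

By (C), and by translation and dilation invariance, it remains to estimate $T_\lambda b$ for an atom $b$ on the unit ball. Thus $\|b\|_2\le1$, and the moments of $b$ vanish up to order $s=\lfloor d(1/p-1)\rfloor$. With $\Theta=\phi(\cdot/6)$, write
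\[
\widehat b(\xi)=(1-\Theta(\xi))\widehat b(\xi)+\sum_{j\ge0}\widehat f_j(2^j\xi),\qquad
\widehat f_j(\xi)=(\Theta(\xi)-\Theta(2\xi))\,\widehat b(2^{-j}\xi).
\]
The first term is covered by \eqref{high}, since $\|\widehat b\|_W\lesssim1$. Each $\widehat f_j$ vanishes on $3Q$, and $\|\widehat f_j\|_W\lesssim2^{-j(s+1)}$ because $\widehat b$ has a zero of order $s+1$ at the origin. The $j$th term contributes $2^{-jd}(T_{\lambda(2^{-j}\cdot)}f_j)(2^{-j}x)$ to $T_\lambda b$. By \eqref{high}, its $H^p$ quasi-norm is $\lesssim A\,2^{j(d(1/p-1)-s-1)}$. The $p$th powers are summable, and so $\|T_\lambda b\|_{H^p}\lesssim A$.
\end{proof}

\begin{remark}
For $a_\nu=c(1+|\nu|)^{-s}$, condition (ii) is H\"ormander's Sobolev condition of order $s$. This sequence lies in $\ell^\sigma$ exactly when $s>d(1/p-1/2)$, which is the range in the theorem of Calder\'on and Torchinsky \cite{CT}.
\end{remark}

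\begin{corollary}
Let $0<p<1$. Every $F\in\mathcal G_{1/p}$ operates on $\M_p(\R^d)$. If $\lambda\in\M_p(\R^d)$ and $T_\lambda$ is invertible on $L^2(\R^d)$, then $T_\lambda$ is invertible on $H^p(\R^d)$.
\end{corollary}

\begin{proof}
Proposition \ref{exp} and Theorem \ref{euclid} give $\|e^{i\lambda}\|\le C\exp(C\|\lambda\|^p)$ for real $\lambda\in\M_p(\R^d)$. Condition (iii) is invariant under complex conjugation and controls $\sup|\lambda|$. So the proof of sufficiency in Theorem \ref{operate} applies, and $1/\lambda=\bar\lambda F(|\lambda|^2)$ is a multiplier whenever $\inf|\lambda|>0$.
\end{proof}

\section{Final remarks}

Our criteria involve a weight or a Hilbert space factorization, and Remark \ref{example} shows that the growth condition \eqref{HL} cannot take their place. They are nevertheless computable. If $g$ is a polynomial, the corners in Theorem \ref{schur} are finitely many finite matrices. The norm of $g$ in $(H^1,H^1)$ is then given, up to absolute constants, by a semidefinite program.

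Among the pairs with $p\le1$, only $q<p=1$ is left open. The necessity proof of Theorem \ref{weak} still works there, but \eqref{pconv} fails for $L^{1,\infty}$. We make no claim for $p>1$, where the question contains the Fourier multiplier problem for $L^p$. It would also be of interest to find the sharp growth of $C(p,\delta)$ in Corollary \ref{wiener}.

\begin{thebibliography}{99}\small

\bibitem{ALZ} L. Arnold, C. Le Merdy, S. Zadeh, $S^1$-bounded Fourier multipliers on $H^1(\R)$ and functional calculus for semigroups, arXiv:2203.16829.

\bibitem{BS} A. Baernstein II, E. Sawyer, Embedding and multiplier theorems for $H^p(\R^n)$, Mem. Amer. Math. Soc. 53 (1985), no. 318.

\bibitem{CT} A. Calder\'on, A. Torchinsky, Parabolic maximal functions associated with a distribution II, Adv. Math. 24 (1977) 101--171.

\bibitem{Co} R. Coifman, A real variable characterization of $H^p$, Studia Math. 51 (1974) 269--274.

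\bibitem{DS} P. Duren, A. Shields, Coefficient multipliers of $H^p$ and $B^p$ spaces, Pacific J. Math. 32 (1970) 69--78.

\bibitem{GGPS} P. Galanopoulos, D. Girela, J. Pel\'aez, A. Siskakis, Generalized Hilbert operators, Ann. Acad. Sci. Fenn. Math. 39 (2014) 231--258.

\bibitem{GR} J. Garc\'ia-Cuerva, J. Rubio de Francia, Weighted Norm Inequalities and Related Topics, North-Holland, Amsterdam, 1985.

\bibitem{GT} Y. Guo, P. Tang, Generalized Hilbert operators on Hardy spaces, arXiv preprint, July 2026.

\bibitem{HL} G. Hardy, J. Littlewood, Notes on the theory of series (XX): Generalizations of a theorem of Paley, Quart. J. Math. Oxford Ser. 8 (1937) 161--171.

\bibitem{HKKR} H. Helson, J.-P. Kahane, Y. Katznelson, W. Rudin, The functions which operate on Fourier transforms, Acta Math. 102 (1959) 135--157.

\bibitem{Ig} S. Igari, Functions of $L^p$-multipliers, T\^ohoku Math. J. 21 (1969) 304--320.

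\bibitem{JVA} M. Jevti\'c, D. Vukoti\'c, M. Arsenovi\'c, Taylor Coefficients and Coefficient Multipliers of Hardy and Bergman-Type Spaces, Springer, Cham, 2016.

\bibitem{Ma} Y. Ma, Vector-Carleson, Calder\'on, and Poisson-atomic criteria for generalized Hilbert operators on $H^p$, $p>2$, arXiv:2609.01116.

\bibitem{Mar} J. Marcinkiewicz, Sur la convergence absolue des s\'eries de Fourier, Mathematica (Cluj) 16 (1940) 66--73.

\bibitem{MP} M. Mateljevi\'c, M. Pavlovi\'c, Multipliers of $H^p$ and BMOA, Pacific J. Math. 146 (1990) 71--84.

\bibitem{Mau} B. Maurey, Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$, Ast\'erisque 11 (1974).

\bibitem{NPW} D. Norrbo, J. Pel\'aez, F. Wu, The boundedness problem for generalized Hilbert operators on Hardy spaces, arXiv:2608.19086.

\bibitem{Ob} D. Oberlin, Translation-invariant operators on $L^p(G)$, $0<p<1$, Michigan Math. J. 23 (1976) 119--122.

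\bibitem{Pa} M. Pavlovi\'c, Function Classes on the Unit Disc, De Gruyter, Berlin, 2014.

\bibitem{Pe} V. Peller, Estimates of functions of power bounded operators on Hilbert spaces, J. Operator Theory 7 (1982) 341--372.

\bibitem{Pi1} G. Pisier, Similarity Problems and Completely Bounded Maps, 2nd ed., Lecture Notes in Math. 1618, Springer, Berlin, 2001.

\bibitem{Pi2} G. Pisier, Multipliers of the Hardy space $H^1$ and power bounded operators, Colloq. Math. 88 (2001) 57--73.

\bibitem{RS} N. Rivi\`ere, Y. Sagher, The converse of Wiener--Levy--Marcinkiewicz theorem, Studia Math. 28 (1966) 133--138.

\bibitem{St} E. Stein, On limits of sequences of operators, Ann. of Math. 74 (1961) 140--170.

\bibitem{STW} E. Stein, M. Taibleson, G. Weiss, Weak type estimates for maximal operators on certain $H^p$ classes, Rend. Circ. Mat. Palermo (2), Suppl. 1 (1981) 81--97.

\bibitem{SZ} E. Stein, A. Zygmund, Boundedness of translation invariant operators on H\"older spaces and $L^p$-spaces, Ann. of Math. 85 (1967) 337--349.

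\bibitem{TW} M. Taibleson, G. Weiss, The molecular characterization of certain Hardy spaces, Ast\'erisque 77 (1980) 67--149.

\bibitem{Tr} H. Triebel, Theory of Function Spaces, Birkh\"auser, Basel, 1983.

\bibitem{Za} M. Zafran, On the spectra of multipliers, Pacific J. Math. 47 (1973) 609--626.

\bibitem{ZH} K. Zhao, Y. Han, Boundedness of operators on Hardy spaces, Taiwanese J. Math. 14 (2010) 319--327.

\end{thebibliography}
\end{document}
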